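\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\H{{\cal H}}
\def\e{\varepsilon}
\def\Om{\Omega}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Zi{{\mathbb Z}[i]}
\def\bH{{\bf H}}
\def\bV{{\bf V}}
\def\bD{{\bf D}}
\def\bO{{\bf O}}
\def\bB{{\bf B}}
\def\bOm{\widetilde{\boldsymbol\Omega}}
\def\FP{\mathop{\rm f.p.}}
\def\Tr{\mathop{\rm Tr}}
\def\la{\langle}
\def\ra{\rangle}

\title{\huge Deformations and Marginal Fields\\ in Conformal Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $Z$ be a unitary two-dimensional conformal field theory in the sense of
Segal, with discrete spectrum and a unique vacuum. Rationality is not assumed.
We prove that every first order deformation of $Z$ that obeys a doubly
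exponential growth bound is generated by a field of weight $(1,1)$: the
partition functions in all genera, the correlation functions and the scaling
dimensions vary as conformal perturbation theory prescribes, and the central
charge does not vary. Conversely, every such field generates a deformation
obeying the bound. Within this class of deformations, the dimension of a
conformal manifold is therefore at most the number of marginal fields, as
conjectured by Kontsevich and Soibelman, and a theory with no marginal field is
rigid. No Lagrangian, interface or locality of the deformation is assumed.
Locality is derived from a topological construction, which expands the vacuum
of two copies of the theory into surfaces where the copies are joined by a neck.
\end{abstract}

\section{Introduction}

The subject of this paper is the origin of continuous families in Conformal
Field Theory.

Longo and Xu \cite{LX} drew a sharp line between rational and irrational
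theories. A split conformal net whose irreducible sectors have conjugates is
either completely rational, hence governed by a modular category \cite{KLM}, or
has uncountably many sectors. Few general structure theorems are available on
the irrational side. The most visible phenomenon there is that two-dimensional
theories occur in families, such as the toroidal and Calabi--Yau models, and one
would like to know what can produce such a family. We first recall the expected
answer, then describe our result and its proof.

{\it Marginal fields.}
Let $Z(\Sigma)$ be the partition function of a theory on a closed surface
$\Sigma$. A field $O$ of weight $(1,1)$ is called marginal. Its expectation value
is a conformally invariant density, so
\begin{equation}\label{intro}
\delta Z(\Sigma)=\int_\Sigma\la O(x)\ra_\Sigma\,dx
\end{equation}
is a natural first order variation of $Z$. It is a working principle of the
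subject that there are no others, apart from a change of normalization. The
principle is usually taken as the starting point \cite{Za,RSZ}, and it appears
in Segal's account of the axioms \cite{Se}. Kontsevich and Soibelman \cite{KS}
conjectured that the theories with bounded central charge and a given spectral
gap form a compact real analytic space, whose dimension at each point is at most
the number of marginal fields; see also \cite{AD}.

For a family of Lagrangians, $O$ is the derivative of the Lagrangian. An abstract
deformation, however, is only a variation of the amplitudes that respects sewing.
Nothing in this definition says that it can be switched on in one part of a
surface and off in the rest.

{\it The theorem.}
We prove the principle from Segal's axioms, for every unitary theory with
discrete spectrum and a unique vacuum (Theorem \ref{main}). The one condition on
the deformation concerns its size. On surfaces of bounded local geometry and area
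$A$, the amplitudes of any theory are at most $e^{CA}$. We ask that their
variations be at most $\exp(e^{o(A)})$, and then call the deformation
\emph{tempered}. The deformations (\ref{intro}) satisfy the much stronger bound
$e^{CA}$ (Proposition \ref{converse}), so the condition excludes none of them.

It follows that the central charge is constant along tempered families, that the
number of moduli is at most the number of marginal fields, and that a theory
without marginal fields cannot be moved.

{\it Earlier work.}
The closest result known to us is due to Komatsu, Kusuki, Meineri and Ooguri
\cite{KKMO}. They obtain a marginal field by a physical argument, assuming that
nearby theories are joined by a conformal interface with differentiable
correlation functions. An interface is a way of deforming on half of the plane,
so this assumption supplies the locality that is proved here. For chiral
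theories, Linshaw and Qi \cite{LQ} prove the rigidity of certain affine vertex
operator algebras by cohomological computations.

{\it Necks.}
The method of \cite{LX} is to join several copies of a net along intervals, and
to read global properties of the net from the resulting topological sectors. In
particular, absence of sectors is equivalent to Haag duality for two intervals.
This duality is in turn related to modular invariance \cite{BCKLM}. We use a
Euclidean counterpart of that construction.

Join a surface to its mirror image by a neck at each vertex of a tiling. The
sides of the tiles double to short closed curves, which cut the new surface into
small pieces. The Leibniz rule then writes any deformation as a sum over the
pieces. Cutting holes at the vertices of a tiling is also the basis of the
lattice models of \cite{BR,CH}, where the original theory is recovered as the
holes shrink.

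That limit is of no use to us, since it cannot be exchanged with the
deformation. The new ingredient is an \emph{exact} formula (Proposition
\ref{series}). It expresses the vacuum of the two copies as a series, each term
of which contains a neck, and whose terms decrease doubly exponentially in the
size of the surfaces involved. Necks can thus be inserted without changing any
amplitude, and every tempered deformation becomes a lattice sum of local fields.
The marginal field is the part of this sum that is independent of the mesh.

{\it What is not proved.}
We do not remove the growth condition, and we do not prove the compactness or the
analytic structure asserted in \cite{KS}. We do not decide which marginal fields
are exactly marginal. Finally, we work with amplitudes on surfaces and make no
claim about constructing them from nets; for genus zero see \cite{HT}.

\section{Theories and their deformations}

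By a \emph{surface} we mean a compact oriented Riemannian $2$-manifold $\Sigma$,
each boundary component of which has a base point and a collar isometric to a
flat cylinder. Boundary components are parametrized with constant speed. We write
$|\Sigma|$ for the area and $\bar\Sigma$ for $\Sigma$ with the opposite
orientation.

A family of surfaces has \emph{bounded geometry} if the widths of the collars and
the injectivity radii of the doubles are bounded below, and each covariant
derivative of the curvature is uniformly bounded. If the areas are bounded too,
the family is precompact for smooth convergence of metrics.

Let $\H$ be a Hilbert space with an antiunitary involution $\Theta$, and let
$(a,b)=\la\Theta a,b\ra$ be the associated symmetric bilinear form. A
\emph{theory} of central charge $c$ is an assignment $Z$ with the following
properties. These are Segal's axioms \cite{Se} for equal left and right central
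charges, in the metric form used in \cite{Ga,GKRV}.
\begin{itemize}
\item[{\bf A.}] {\it Amplitudes.} $Z(\Sigma)$ is a vector in the Hilbert tensor
product of copies of $\H$, one for each boundary component. It is invariant under
oriented isometries, multiplicative under disjoint unions, and continuous in
$\Sigma$.
\item[{\bf B.}] {\it Sewing.} Cut $\Sigma$ along disjoint closed geodesics with
flat neighborhoods, so that the two sides of each cut lie in different pieces.
Then $Z(\Sigma)$ is the contraction, by $(\cdot,\cdot)$, of the amplitudes of the
pieces.
\item[{\bf C.}] {\it Weyl covariance.} If $\sigma$ is locally constant near
$\partial\Sigma$ and $K$ is the curvature of $g$, then
\[
Z(\Sigma,e^{2\sigma}g)=e^{cS(\sigma)}Z(\Sigma,g),\qquad
S(\sigma)=\frac1{24\pi}\int_\Sigma\big(|d\sigma|^2+2K\sigma\big).
\]
\item[{\bf D.}] {\it Unitarity.} $Z(\bar\Sigma)$ is obtained from $Z(\Sigma)$ by
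applying $\Theta$ to each factor.
\item[{\bf E.}] {\it Spectrum and vacuum.} The flat cylinder of circumference
$2\pi$, length $s$ and twist $\theta$ acts as $e^{cs/12}e^{-sD+i\theta P}$. Here
$D=L_0+\bar L_0\geq0$ and $P=L_0-\bar L_0$ are self-adjoint, and $\ker D=\C\Om$
with $(\Om,\Om)=1$. The amplitude of the standard disc is a non-zero multiple of
$\Om$.
\end{itemize}
The standard disc is the unit disc with a conformal metric equal to $|dz/z|$ near
the boundary. By the Cauchy--Schwarz inequality, the norm of a contraction as in
{\bf B} is at most the product of the norms of the factors. By {\bf A} and
{\bf E}, $e^{-sD}$ is Hilbert--Schmidt, so $D$ has discrete spectrum. We let
$\Delta_1>0$ be a lower bound for its non-zero eigenvalues.

\subsection{Local fields}

Let $V_\Delta$ be the eigenspace of $D$ of \emph{dimension} $\Delta$, and
$V=\bigoplus_\Delta V_\Delta$ the space of \emph{fields}. The eigenvalues of $P$
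are the \emph{spins}, and $\H^{1,1}$ is the space of fields of dimension $2$ and
spin $0$.

Let $M$ be a closed surface containing disjoint flat discs with centers $z_i$ and
radii $r_i$, and let $b_i\in\H$. We define
$\la b_1(z_1,r_1)\cdots b_n(z_n,r_n)\ra_M$ by removing the discs, making the
metric cylindrical near the holes, and contracting the amplitude with the $b_i$.
The scalar factor is fixed by requiring that an insertion of $\Om$ have no
effect. Correlation functions $\la\cdots\ra_\C$ on the plane are those on the
sphere, divided by the partition function of the sphere.

By sewing, several insertions inside a disc amount to a single insertion in that
disc, and
\[
b(z,e^{-s}r)=(e^{-sD}b)(z,r).
\]
For $a\in V_\Delta$, the insertion $a(z)=r^{-\Delta}a(z,r)$ is thus independent
of $r$.

We shall use some standard consequences of the axioms \cite{Se,Ga}. The space $V$
is a unitary module for two commuting Virasoro algebras, and $L_n$ is the
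transpose of $L_{-n}$. Insertions of fields depend smoothly on their positions,
also as $\H$-valued functions, with $L_{-1},\bar L_{-1}$ acting as
$\partial,\bar\partial$. The space $V$ is spanned by quasi-primary fields and
their derivatives. On quasi-primary fields of given dimension and spin,
$\la a(1)b(0)\ra_\C=\pm(a,b)$. The two-point function is non-degenerate on
$\bigoplus_{\Delta\leq E}V_\Delta$ for every $E$.

By unitarity every $O\in\H^{1,1}$ is primary, so $\la O(x)\ra_\Sigma\,dx$ is a
conformally invariant density. Its zero mode $o$ preserves dimension and spin and
is symmetric for $(\cdot,\cdot)$. It is characterized by the fact that
$|z|^{-2}(oa)(0)$ is the term of order $|z|^{-2}$ in the angular average of
$O(z)a(0)$.

\subsection{The size of amplitudes}

The first lemma allows us to cut along curves that are not geodesics.

\begin{lemma}\label{collar}
Consider smooth closed curves $\gamma$ in surfaces of bounded geometry. Assume
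that their geodesic curvatures have uniformly bounded derivatives of each order,
and that they have tubular neighborhoods $N$ of a fixed width. There is a
function $\sigma$ supported in $N$, depending only on $(N,g)$, such that the core
of the annulus $N$ is a geodesic of $e^{2\sigma}g$ with a flat neighborhood of
uniform width. Each derivative of $\sigma$ is uniformly bounded. In particular
$|S(\sigma)|\leq C\,{\rm length}(\gamma)$.
\end{lemma}
\begin{proof}
Let $u$ be harmonic on $N$, with boundary values $0$ and $1$; the core is
$\{u=1/2\}$. The metric $|\nabla u|^2g$ is that of a flat cylinder of height $1$.
The hyperbolic metric of $N$ is $(\pi|\nabla u|/\sin\pi u)^2g$, and by Koebe's
theorem it is uniformly comparable to ${\rm dist}(\cdot,\partial N)^{-2}g$. The
set $\{1/5\leq u\leq4/5\}$ stays at a uniform distance from $\partial N$, by a
barrier argument. Hence $\log|\nabla u|$ is bounded on this set, and so are its
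derivatives by elliptic regularity. Take $\sigma=\phi(u)\log|\nabla u|$, where
$\phi$ is a fixed cutoff supported in $(1/5,4/5)$ and equal to $1$ on
$[1/4,3/4]$.
\end{proof}

\begin{lemma}\label{apriori}
On a family of bounded geometry, $\|Z(\Sigma)\|\leq e^{C(1+|\Sigma|)}$.
\end{lemma}
\begin{proof}
By {\bf B} and {\bf D}, $\|Z(\Sigma)\|^2$ is the partition function of the double,
so we may assume that $\Sigma$ is closed. Put $A=1+|\Sigma|$. Choose a
triangulation with $O(A)$ triangles of uniformly bounded shape and comparable
size. Remove a coordinate disc around each vertex, and make the metric
cylindrical near the holes by a uniformly bounded conformal factor. We get a
surface $\Sigma^\circ$, and we may take the edges to be radial near the holes.

Up to a factor $e^{O(A)}$, $Z(\Sigma)$ is the contraction of $Z(\Sigma^\circ)$
with vacuum vectors. Hence $|Z(\Sigma)|^2$ is at most $e^{O(A)}$ times the
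partition function of the double of $\Sigma^\circ$. In this double the edges
become disjoint closed curves, which cut it into $O(A)$ pairs of pants. After
applying Lemma \ref{collar}, at the cost of another factor $e^{O(A)}$, the pants
range in a precompact family. Their amplitudes are therefore bounded, and
{\bf B} gives the estimate.
\end{proof}

\subsection{First order deformations}

Let $R=\C[\e]/(\e^2)$. On $R$-valued scalars, vectors and operators we use the
submultiplicative norm $\|x+\e y\|=\|x\|+\|y\|$.

A \emph{deformation} of $Z$ is a pair $(\delta Z,\delta c)$ such that
$\tilde Z=Z+\e\,\delta Z$ and $\tilde c=c+\e\,\delta c$ satisfy {\bf A}, {\bf B}
and {\bf C} over $R$. It need not be unitary. Deformations form a vector space.
We call a deformation \emph{tempered} if, for each family of bounded geometry and
each $\eta>0$, there is a constant $C$ with
\begin{equation}\label{tempered}
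\|\delta Z(\Sigma)\|\leq C\exp\big(e^{\eta|\Sigma|}\big)
\end{equation}
on that family.

Let $\tilde T_{s,\theta}$ be the deformed cylinder amplitude multiplied by
$e^{-\tilde cs/12}$, and put $\tilde T_s=\tilde T_{s,0}=e^{-sD}+\e\,\delta T_s$.
This is a continuous semigroup of symmetric Hilbert--Schmidt operators. The
deformed disc amplitude is $\tilde d\,\tilde\Om$, where $\tilde d\in R$ is
invertible and $(\tilde\Om,\tilde\Om)=1$. By {\bf C},
$\tilde T_{s,\theta}\tilde\Om=\tilde\Om$.

For a field $a$ of dimension $\Delta$ and spin $p$, let $\tilde a$ be its image
under the Riesz projection onto the corresponding joint generalized eigenspace of
the $\tilde T_{s,\theta}$. Then $\tilde a\equiv a$ modulo $\e$, and
\[
\tilde T_{s,\theta}\,\tilde a=e^{-s\Delta+i\theta p}(\tilde a-\e s\,\Gamma a)
\]
for a linear map $\Gamma$ on $V$ that preserves dimension and spin. There is no
term in $\e\theta$, by periodicity. The map $\Gamma$ is the matrix of anomalous
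dimensions. It is symmetric because $\tilde T_s$ is.

The component of $\tilde T_s$ on dimensions greater than $E$ is $O(e^{-Es})$ as
$s\to\infty$. In particular
\begin{equation}\label{limit}
\tilde T_s\longrightarrow\tilde\Om\otimes\tilde\Om
\end{equation}
in Hilbert--Schmidt norm.

Deformed insertions are defined as before, with $\tilde\Om$ in place of $\Om$ and
with $\tilde a(z)=r^{-\Delta}(\tilde a-\e\log r\,\Gamma a)(z,r)$. For a product
$X=a_1(z_1)\cdots a_n(z_n)$, we write $\delta\la X\ra$ for the coefficient of
$\e$ in the deformed correlation function of the $\tilde a_i(z_i)$. If $B$ is a
linear map on fields, we put
\[
B\cdot X=\sum_i a_1(z_1)\cdots(Ba_i)(z_i)\cdots a_n(z_n).
\]

The integral of $\la O(z)X\ra$ over the region where all $|z-z_i|>r$ has an
expansion, as $r\to0$, in powers of $r$ and $\log r$. Its constant term is the
Hadamard finite part $\FP\int$.

\begin{theorem}\label{main}
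Let $(\delta Z,\delta c)$ be a tempered deformation of a theory $Z$. There are
$O\in\H^{1,1}$, $\alpha\in\C$ and a linear map $B:V\to V$ preserving dimension and
spin, such that the following hold.

$(a)$: For every product $X$ of fields at distinct points,
\[
\delta\la X\ra_\C=\FP\int_\C\la O(z)X\ra_\C\,d^2z+\la B\cdot X\ra_\C .
\]

$(b)$: $\Gamma=-2\pi o$.

$(c)$: $\delta c=0$.

$(d)$: For every closed surface $\Sigma$,
\[
\delta Z(\Sigma)=\alpha\,\chi(\Sigma)Z(\Sigma)+\int_\Sigma\la O(x)\ra_\Sigma\,dx .
\]
\end{theorem}

The terms with $B$ and $\alpha$ are trivial: they come from a linear redefinition
of the fields and from multiplying $Z(\Sigma)$ by $e^{\e\alpha\chi(\Sigma)}$.
Parts $(a)$--$(c)$ are proved in Sect.~\ref{marg}, and part $(d)$ in
Sect.~\ref{genus}. Until Sect.~\ref{genus} we fix a tempered deformation.

\section{The vacuum as a sum of necks}

We now use two copies of the theory, with opposite orientations. The
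\emph{doubled} amplitude of $\Sigma$ is $\tilde Z(\Sigma\sqcup\bar\Sigma)$. Its
state space is $\bH=\H\otimes\H$, with fields $\bV=V\otimes V$, dimension operator
$\bD=D\otimes1+1\otimes D$ and deformed vacuum $\bOm=\tilde\Om\otimes\tilde\Om$.

We also allow some boundary components of $\Sigma$ to be declared \emph{rims}.
The doubled amplitude is then that of the surface obtained by gluing $\Sigma$ to
$\bar\Sigma$ along the rims.

Two pieces are needed. The first is the unit disc with the two round discs of
radius $1/4$ and centers $\pm1/2$ removed. We give it a conformal metric for
which the three boundary circles have flat collars, length $2\pi$ and their
angular parametrizations. Filling in the two holes gives back the standard disc.
So its doubled amplitude, multiplied by an invertible element of $R$, is a
bounded bilinear map
\[
\mu:\bH[\e]\times\bH[\e]\to\bH[\e],\qquad \mu(\bOm,\bOm)=\bOm .
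\]

The second is the \emph{neck}: a flat cylinder of circumference $2\pi$ and length
$m$, one end of which is a rim. Its doubled amplitude, suitably normalized, is the
vector $\nu=\tilde T_{2m}\in\bH[\e]$. Put $M=\max(1,\|\mu\|)$. By (\ref{limit}) we
can fix $m$ so that
\[
M\|\bOm-\nu\|\leq1/2 .
\]

A \emph{word} of length $0$ is the vector $\nu$. A word of length $\ell+1$ is an
expression $\mu(w,b)$ or $\mu(b,w)$, where $w$ is a word of length $\ell$ and
$b\in\bH[\e]$ is called a \emph{side state}.

Geometrically, a word $w$ of length $\ell$ is a tube $G_w$ made of $\ell$ pairs of
pants and ending in a neck, with a side state inserted in each of the $\ell$ side
holes. As a vector, $w$ is the doubled amplitude of $G_w$ contracted with the side
states, times a scalar of norm $e^{O(1+\ell)}$.

\begin{proposition}\label{series}
There are sets $W_j$, $j\geq0$, each consisting of $2^j$ words of length $2j+1$,
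such that
\[
\bOm=\sum_{j\geq0}\ \sum_{w\in W_j}w .
\]
All side states have norm at most $\max(1,\|\bOm\|)$. For $j\geq1$, each
$w\in W_j$ has a side state of norm at most $2^{-2^{j-1}}$. In particular the
series converges absolutely.
\end{proposition}
\begin{proof}
Put $g_0=\nu$, $r_0=\bOm-\nu$, and
\[
g_{j+1}=\mu(g_j,\bOm)+\mu(r_j,g_j),\qquad r_{j+1}=\mu(r_j,r_j).
\]
If $\bOm=g_j+r_j$, then
\[
\bOm=\mu(g_j,\bOm)+\mu(r_j,\bOm)=g_{j+1}+r_{j+1}.
\]
So $\bOm=g_j+r_j$ for all $j$. By induction, $M\|r_j\|\leq2^{-2^j}$, and $g_j$ is
a sum of $2^j$ words of length $j$ with side states among
$\bOm,r_0,\dots,r_{j-1}$.

Let $\Lambda_j=\mu(r_j,\cdot)$, so that $\bOm=\mu(g_j,\bOm)+\Lambda_j\bOm$.
Applying this identity for $j=0,1,\dots,k$ in turn gives
\[
\bOm=\sum_{j=0}^{k}\Lambda_0\cdots\Lambda_{j-1}\,\mu(g_j,\bOm)
+\Lambda_0\cdots\Lambda_k\bOm .
\]
The last term tends to zero. The $j$-th summand is a sum of $2^j$ words of length
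$2j+1$. For $j\geq1$, each of them has $r_{j-1}$ as a side state.
\end{proof}

\section{Locality of deformations}

Let $\T=\C/L\Zi$ be a flat square torus, with $L\geq3$ an integer. On $\T$ we use
the doubled theory. A field $a\in V$ is inserted as $a\otimes\Om$, and in the
deformed theory as $\tilde a\otimes\tilde\Om$. Put $\rho=0.85$.

\begin{proposition}\label{local}
There are a vector $\Phi\in\bH$ and a linear map $\Psi:V\to\bH$, independent of
$L$, with the following property. Let $X=a_1(z_1)\cdots a_n(z_n)$, $n\geq0$, where
the $z_i$ are distinct points of $\Zi/L\Zi$. Let $X_i$ be $X$ with the $i$-th
factor omitted. Then
\begin{equation}\label{lattice}
\delta\la X\ra_\T=\sum_{x\neq z_1,\dots,z_n}\la\Phi(x,\rho)X\ra_\T
+\sum_i\la(\Psi a_i)(z_i,\rho)X_i\ra_\T ,
\end{equation}
where $x$ runs over $\Zi/L\Zi$.
\end{proposition}
\begin{proof}
{\it Inserting the necks.} Tile $\T$ by the unit squares centered at the points
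$x$, which we call cells. Remove the discs of radius $1/10$ around all centers and
all vertices. Fix a periodic conformal metric, independent of $L$, for which the
holes have flat collars, length $2\pi$ and their angular parametrizations.

Insert $\bOm$ in the holes at the vertices. In the hole at a center $x$, insert
the vector $b_x$ representing $\tilde a_i(z_i)$ if $x=z_i$, and $b_x=\bOm$
otherwise. By {\bf C}, the result is the deformed correlation function of $X$
multiplied by $\tilde\kappa^{L^2}$, for a fixed invertible $\tilde\kappa\in R$.
This factor contributes one constant per cell to $\delta\la X\ra_\T$. That
contribution has the form (\ref{lattice}), so we may disregard it.

Now expand $\bOm$ at every vertex by Proposition \ref{series}. We get an
absolutely convergent sum over the assignments ${\bf w}=(w_v)$ of a word to each
vertex $v$. The term ${\bf w}$ is, up to the scalars of the words, the deformed
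amplitude of a surface $\Sigma_{\bf w}$ contracted with the side states and the
$b_x$. To obtain $\Sigma_{\bf w}$, attach the tube $G_{w_v}$ at each vertex $v$
and glue the result to its mirror image along the rims.

{\it Cutting into cells.} For each of the two inner boundaries of the pair of
pants, fix four disjoint smooth arcs joining the outer boundary to it. We take
them radial near both ends, with angles $0,\pi/2,\pi,3\pi/2$ at both ends.
Following these arcs, and straight lines in the neck, each side $e$ of the tiling
extends to an arc from one rim to another. It doubles to a smooth closed curve
$\gamma_e$ in $\Sigma_{\bf w}$.

The curves $\gamma_e$ are disjoint, and cut $\Sigma_{\bf w}$ into one piece $C_x$
for each cell. This piece is the double of the cell with four strips attached at
its corners. Each side hole lies in one such strip.

Only finitely many shapes of pieces and arcs are used. Hence the surfaces
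$\Sigma_{\bf w}$ have bounded geometry, and Lemma \ref{collar} applies to the
$\gamma_e$ uniformly, with disjoint thin neighborhoods. It provides conformal
factors $\sigma_e$, and we replace each $\gamma_e$ by the corresponding core. The
factor $\sigma_e$ and the base point of the core depend only on the two words at
the ends of $e$. By {\bf B} and {\bf C}, the term ${\bf w}$ is a contraction of
the following factors:
\begin{itemize}
\item the amplitudes $\tilde Z(C_x)$, taken in the new metric;
\item the scalars $e^{-\tilde cS(\sigma_e)}$ and the scalars of the words;
\item the side states and the vectors $b_x$.
\end{itemize}
Its coefficient of $\e$ is a sum of terms, in each of which one factor is varied
and all the others are undeformed. We attribute every factor to a cell that
contains or touches it, by a translation invariant rule.

{\it The contribution of one cell.} Consider the terms attributed to $x$. In them
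we can undo, by {\bf B} and {\bf C} for the undeformed theory, all cuts and
conformal factors except the four around $x$. Since $1/\sqrt2+1/10<\rho<9/10$,
the disc $|z-x|<\rho$ contains the cell and the four holes at its corners, and
meets no other hole apart from the central one.

The terms attributed to $x$ therefore add up to an insertion
$\Phi_{w_1,\dots,w_4}(x,\rho)$ in the undeformed theory. The vector
$\Phi_{w_1,\dots,w_4}\in\bH$ depends only on the four words at the corners of
$x$, and linearly on $b_x$. At every other vertex there remains the undeformed
part of its word.

Let $w_k\in W_{j_k}$ and $J=\max_k j_k$. The contribution of $\delta Z(C_x)$ is
its contraction with the side states, with $b_x$, and with $Z(C'_x)$, where $C'_x$
is the rest of the surface lying over the disc. The surfaces $C_x$ and $C'_x$
range in a family of bounded geometry and have area $O(1+J)$. We estimate
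$\delta Z(C_x)$ by (\ref{tempered}), with $\eta$ sufficiently small, and
$Z(C'_x)$ by Lemma \ref{apriori}. All scalars are $e^{O(1+J)}$. The other terms
attributed to $x$ are estimated in the same way, using Lemma \ref{apriori} only.

For $J\geq1$, Proposition \ref{series} supplies a side state of norm at most
$2^{-2^{J-1}}$; this norm bounds both the state and its variation. Thus
\[
\|\Phi_{w_1,\dots,w_4}\|\leq
C\exp\big(2^{J/2}\big)\,e^{CJ}\,2^{-2^{J-1}}\,\|b_x\| .
\]
There are only $e^{O(J)}$ quadruples of words with a given $J$. So the sum of
these vectors over all quadruples converges absolutely.

We may therefore sum over ${\bf w}$ separately for each $x$. The words at the
other vertices sum to the undeformed vacuum. The four words at the corners give
$\Phi$ if $b_x=\bOm$, and give $\Psi a_i$ if $x=z_i$.
\end{proof}

\section{The marginal field}\label{marg}

Formula (\ref{lattice}) holds for every mesh, while its left side does not
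involve a mesh. We exploit this by letting the mesh tend to zero.

Suppose that a sequence has the form $f(N)=\sum_uP_u(N)u^N+o(1)$, where the sum
is over finitely many $u\geq1$ and the $P_u$ are polynomials. Then the $P_u$ are
unique, and we call $P_1(0)$ the \emph{constant term} of $f$. This applies if
$\sum f(N)t^N$ extends meromorphically to a disc of radius greater than $1$, with
all its poles on the positive axis. In that case $P_1$ is determined by the
principal part at $t=1$.

We say that points are \emph{separated} if their mutual distances exceed $10$.

\begin{lemma}\label{torus}
There are $\bO\in\bV$ of dimension $2$ and a linear map $\bB:V\to\bV$ preserving
dimension, such that
\[
\delta\la X\ra_\T=\FP\int_\T\la\bO(z)X\ra_\T\,d^2z+\la\bB\cdot X\ra_\T
\]
for all $L>10$ and all products $X$ of fields at separated points.
\end{lemma}
\begin{proof}
By continuity we may assume that the $z_i$ have dyadic coordinates. Let $a_i$
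have dimension $\Delta_i$. For large $N$, apply Proposition \ref{local} to the
configuration dilated by $2^N$, and scale back. This gives
\begin{align}\label{mesh}
\delta\la X\ra_\T={}&N\log2\,\la\Gamma\cdot X\ra_\T
+\sum_i2^{N\Delta_i}\la(\Psi a_i)(z_i,2^{-N}\rho)X_i\ra_\T\notag\\
&+\sum_{x\in2^{-N}\Zi,\ x\neq z_i}\la\Phi(x,2^{-N}\rho)X\ra_\T .
\end{align}
We compute the constant terms on the right. The first term has none. For the
second, expand $\Psi a_i$ in eigenvectors of $\bD$. Its constant term is the
insertion at $z_i$ of the component of dimension $\Delta_i$, times
$\rho^{\Delta_i}$. This is of the form $\la\bB\cdot X\ra_\T$.

For the lattice sum, let $\Phi_\Delta$ be the components of $\Phi$ and put
$\bO=\rho^2\Phi_2$. For every $E$,
\begin{equation}\label{expand}
\Phi(x,2^{-k}\rho)=\sum_{\Delta\leq E}(2^{-k}\rho)^\Delta\,\Phi_\Delta(x)
+b_k(x,1/8),\qquad\|b_k\|=O(2^{-kE}).
\end{equation}
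Choose a smooth radial function $\phi$, equal to $1$ for $|z|\leq1$ and to $0$ for
$|z|\geq2$. We split the sum by means of the functions $\phi(x-z_i)$ and
$\phi_0=1-\sum_i\phi(x-z_i)$.

By Poisson summation, the sum of a smooth periodic or compactly supported
function over $2^{-k}\Zi$ is $4^k$ times its integral, up to an error smaller than
any power of $2^{-k}$. By (\ref{expand}), the part of the sum weighted by
$\phi_0$ thus has constant term $\int\phi_0\la\bO(z)X\ra_\T\,d^2z$.

It remains to treat the part near one point $z_i$. We take $z_i=0$ and write
$a=a_i$, $\Delta=\Delta_i$. Put $\psi(z)=\phi(z)-\phi(2z)$. For non-zero
$x\in2^{-N}\Zi$ we have $\phi(x)=\sum_{j=0}^N\psi(2^jx)$. Define $\Xi_k\in\bH$,
linearly in $a$, by
\[
\Xi_k(0,4)=\sum_{x\in2^{-k}\Zi}\psi(x)\,\Phi(x,2^{-k}\rho)\,a(0).
\]
Let $F$ be the bounded functional $F(b)=\la b(0,4)X_i\ra_\T$. By scaling, the part
in question is
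\[
f(N)=\sum_{j=0}^NF\big(2^{j(\Delta-\bD)}\,\Xi_{N-j}\big).
\]
Its generating function is
\begin{equation}\label{generating}
\sum_Nf(N)t^N=F\Big(\big(1-t\,2^{\Delta-\bD}\big)^{-1}\Xi(t)\Big),
\qquad\Xi(t)=\sum_k\Xi_kt^k .
\end{equation}
The resolvent here is meromorphic, since $2^{-\bD}$ is compact.

By (\ref{expand}) and Poisson summation, for every $E$ the vector $\Xi_k$ is a
finite sum of fixed vectors times $2^{k(2-\Delta')}$, up to $O(2^{k(2-E)})$. So
$\Xi(t)$ is meromorphic, with simple poles on the positive axis. Near $t=1$,
\[
\Xi(t)=\frac{\xi}{1-t}+\Xi^{\rm reg}(t),\qquad
\xi(0,4)=\int\psi(z)\,\bO(z)\,a(0)\,d^2z,
\]
with $\Xi^{\rm reg}$ holomorphic.

Substitute this in (\ref{generating}). The term $\Xi^{\rm reg}$ contributes the
principal part $F(\Pi_\Delta\Xi^{\rm reg}(1))/(1-t)$, where $\Pi_\Delta$ is the
spectral projection of $\bD$. The vector $\Pi_\Delta\Xi^{\rm reg}(1)$ has
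dimension $\Delta$ and depends only on $a$, so it can be absorbed in $\bB a$.

The term $\xi/(1-t)$ contributes the generating function of
\[
\sum_{j=0}^NF\big(2^{j(\Delta-\bD)}\xi\big)
=\int\big(\phi(z)-\phi(2^{N+1}z)\big)\la\bO(z)X\ra_\T\,d^2z .
\]
This smooth cutoff is an average of sharp cutoffs at radii comparable to
$2^{-N}$. Its constant term therefore differs from
$\FP\int\phi\la\bO(z)X\ra_\T$ by a fixed multiple of the coefficient of the
logarithm. That coefficient is again the insertion of a field of dimension
$\Delta$ depending only on $a$, and we absorb it in $\bB a$.

Adding these contributions, and equating the constant terms in (\ref{mesh}),
proves the lemma.
\end{proof}

We now remove the second copy of the theory, by letting the torus become large.

\begin{lemma}\label{plane}
There are $O\in\H^{1,1}$ and $B:V\to V$, preserving dimension and spin, such that
the formula of Theorem \ref{main}$(a)$ holds at separated points.
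\end{lemma}
\begin{proof}
Fix $X$, with all its points well inside the disc $|z|<r_0$. The deformed doubled
partition function of $\T$ is independent of $L$, and its undeformed part
$\la1\ra_\T$ is positive. Regard $X$ as one insertion in that disc. By scaling and
(\ref{limit}), as $L\to\infty$,
\[
\delta\la X\ra_\T\longrightarrow
\la1\ra_\T\,\delta\la X\ra_\C+\delta\la1\ra_\T\,\la X\ra_\C .
\]
Lemma \ref{torus} with $n=0$ gives $\delta\la1\ra_\T=\int_\T\la\bO\ra_\T$. Hence
$\la1\ra_\T\,\delta\la X\ra_\C$ is the limit of
\begin{equation}\label{connected}
\FP\int_\T\Big(\la\bO(z)X\ra_\T-\la\bO(z)\ra_\T\la X\ra_\C\Big)d^2z
+\la\bB\cdot X\ra_\T .
\end{equation}

Let $z$ lie in the fundamental square centered at $0$, with $|z|>4r_0$. View
$\bO(z)$ and $X-\la X\ra_\C\,1$ as insertions in discs of radius $|z|/4$, centered
at $z$ and at $0$. The corresponding vectors have norms $O(|z|^{-2})$ and
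$O(|z|^{-\Delta_1})$. The amplitude of this pair of discs is bounded uniformly in
$z$ and $L$. Indeed, for $|z|\leq L/10$ they can be enclosed in a disc of radius
$2|z|$, and the other configurations form a compact set up to scale.

So the integrand in (\ref{connected}) is $O(|z|^{-2-\Delta_1})$, uniformly in $L$.
The finite part over $|z|\leq4r_0$ is the expectation of a fixed vector inserted
in a fixed disc. By dominated convergence, (\ref{connected}) tends to $\la1\ra_\T$
times the same expression on the plane, where $\la\bO\ra_\C=0$.

On the plane, the second copy now contains at most one field, and only its vacuum
component has a non-zero expectation. We may thus replace $\bO$ and $\bB a$ by
their contractions with $\Om$ in the second factor. This gives the formula, with
a field $O$ of dimension $2$ and a map $B$ preserving dimension.

The deformed correlation functions are covariant under rotations, with undeformed
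spins. So the formula remains true when $O$ and $B$ are rotated. Averaging over
the rotations gives $O$ of spin zero and $B$ preserving spin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, $(a)$--$(c)$]
Dilate all the points by $\lambda$, and multiply by $\lambda^{\sum\Delta_i}$. The
left side of the formula in $(a)$ changes by $-\log\lambda\,\la\Gamma\cdot X\ra_\C$.
The right side changes by $2\pi\log\lambda\,\la o\cdot X\ra_\C$, because the
logarithmic term of the cut-off integral is $-2\pi\log r\,\la o\cdot X\ra_\C$.

Any configuration is separated after a large dilation. So Lemma \ref{plane}
implies, for $\Gamma'=\Gamma+2\pi o$, that
\[
\la\Gamma'\cdot X\ra_\C=0\quad\text{for all }X .
\]
The two sides of $(a)$ thus scale in the same way, and $(a)$ holds for all
configurations.

The last identity says that $\Gamma'$ is antisymmetric for the two-point function.
Differentiating it and using non-degeneracy, we see that $\Gamma'$ commutes with
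$L_{-1}$ and $\bar L_{-1}$. It is symmetric for $(\cdot,\cdot)$, so it also
commutes with $L_1$ and $\bar L_1$, and preserves quasi-primary fields. On those
of given dimension and spin it is both symmetric and antisymmetric, hence zero.
Their derivatives span $V$, so $\Gamma'=0$. This proves $(b)$.

Let $\T_s$ be the rectangular torus with sides $2\pi$ and $s$. By sewing,
$\tilde Z(\T_s)=e^{\tilde cs/12}\Tr\tilde T_s$. The diagonal block of $\delta T_s$
on $V_\Delta$ is $-se^{-s\Delta}\Gamma$. Hence, by $(b)$,
\[
\delta Z(\T_s)=\frac{s\,\delta c}{12}Z(\T_s)+2\pi s\,e^{cs/12}\Tr(oe^{-sD})
=\frac{s\,\delta c}{12}Z(\T_s)+\int_{\T_s}\la O\ra_{\T_s}.
\]
The tori $\T_s$ and $\T_{4\pi^2/s}$ are isometric up to scale. So $Z$, $\delta Z$
and $\int\la O\ra$ take the same values on both. As $Z(\T_s)>0$, we get
$(s-4\pi^2/s)\,\delta c=0$ for all $s$, which proves $(c)$.
\end{proof}

\section{Surfaces of arbitrary genus}\label{genus}

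We first construct the deformation generated by a marginal field. The idea is
standard \cite{Se,RSZ}. Some care is needed at the boundary to obtain Hilbert
space vectors with the required bound.

\begin{proposition}\label{converse}
For every $O\in\H^{1,1}$ there is a deformation $(\delta_OZ,0)$, linear in $O$,
with the following properties.

$(i)$: $\delta_OZ(\Sigma)=\int_\Sigma\la O(x)\ra_\Sigma\,dx$ for closed $\Sigma$.

$(ii)$: $\|\delta_OZ(\Sigma)\|\leq e^{C(1+|\Sigma|)}$ on families of bounded
geometry.

$(iii)$: The formula of Theorem \ref{main}$(a)$ holds for $\delta_OZ$, with this
$O$ and some $B$.
\end{proposition}
\begin{proof}
Let ${\cal O}$ be the integral of $O$ around the cylinder of circumference $2\pi$,
regarded as a symmetric form on $V$. Let $\Pi_E$ be the spectral projections of
$D$. Fix a smooth even function $h$, supported in $[-1,1]$, with $h(0)=1$. Put
\[
k_s(E,E')=\frac{e^{-sE'}-e^{-sE}}{E-E'},\qquad
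m_s(E,E')=\frac{h(E-E')e^{-sE'}-e^{-sE}}{E-E'},
\]
extended by continuity to $E=E'$. The integral of $O$ over a cylinder of length
$s$ is $e^{cs/12}\sum k_s(E,E')\Pi_E{\cal O}\Pi_{E'}$. Define
\[
M_s=e^{cs/12}\sum_{E,E'}m_s(E,E')\,\Pi_E{\cal O}\Pi_{E'} .
\]
Since $|m_s(E,E')|\leq Ce^{-sE}$ for bounded $s$, the Hilbert--Schmidt norm of
$M_se^{-sD}$ is at most a constant times that of $e^{-sD}{\cal O}e^{-sD}$.

Remove from $\Sigma$ part of the collar of each boundary component, obtaining
$\Sigma'$. Let $s_l$ be the length of the $l$-th removed cylinder, rescaled to
circumference $2\pi$. We define $\delta_OZ(\Sigma)$ as
$\int_{\Sigma'}\la O(x)\ra_\Sigma\,dx$ plus one term for each $l$. That term is
obtained from $Z(\Sigma')$ by applying $M_{s_l}$ at the $l$-th boundary and the
cylinder amplitudes at the others.

One checks directly that
\begin{gather*}
m_{s+s'}(E,E')=m_s(E,E')e^{-s'E'}+e^{-sE}k_{s'}(E,E'),\\
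e^{-sE}m_s(E,E')+m_s(E',E)e^{-sE'}=k_{2s}(E,E').
\end{gather*}
The first identity shows that the definition is independent of the $s_l$. The
second gives the sewing axiom. Weyl covariance holds because $O$ is primary of
weight $(1,1)$. Property $(i)$ is clear. For $(ii)$, remove a fixed fraction of
each collar, and apply Lemma \ref{apriori} to the surfaces with one additional
hole that carries $O$.

On the sphere $\la O\ra=0$, so the normalization of the correlation functions is
not deformed. The definition then gives, for small $r$,
\[
\delta\la X\ra_\C=\log r\,\la\Gamma\cdot X\ra_\C
+\int_{|z-z_i|>2r}\la O(z)X\ra_\C\,d^2z
+\sum_ir^{-\Delta_i}\la(\Psi'a_i)(z_i,4r)X_i\ra_\C ,
\]
where $\Psi':V\to\H$ is linear and independent of $r$. Taking the constant term as
$r\to0$, and averaging $B$ over the rotations, gives $(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(d)$]
Subtract $\delta_OZ$ from the given deformation. The difference is a tempered
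deformation with $\delta c=0$, satisfying $(a)$ with $O=0$. The proof of $(b)$
shows that it has $\Gamma=0$. After replacing $\tilde a$ by $\tilde a-\e Ba$, its
correlation functions on the plane are exactly the undeformed ones. Write
$\tilde d=d(1+\e\alpha)$ for the coefficient of the disc amplitude. We must show
that $\delta Z(\Sigma)=\alpha\chi(\Sigma)Z(\Sigma)$, and we may take $\Sigma$
connected.

This holds for the sphere, which is glued from two discs. It holds for tori,
whose partition functions are traces and have $\Gamma=\delta c=0$. Assume from now
on that the genus is at least two.

{\it M\"obius coordinates.} Let $\tilde N(q,b)$ be the deformed amplitude of the
annulus between the unit circle and its image under $z\mapsto qz/(1-bz)$,
normalized to fix $\tilde\Om$. For $0<\lambda<1$ and $s=-\log\lambda$, sewing gives
\[
\tilde N(q,b)\,\tilde T_s=\tilde T_s\,\tilde N(q,\lambda b).
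\]
Let $\lambda\to0$. We find that $\tilde N(q,b)$ does not raise the dimension of
deformed fields, and that its diagonal blocks are those of the dilation
$\tilde N(q,0)$. These blocks are undeformed.

Consequently a M\"obius change of local coordinate acts on fields by the
undeformed operator followed by $1+\e A$, where $A$ depends on the change of
coordinate and strictly lowers the dimension.

The deformed and undeformed two-point functions are equal, and both are M\"obius
covariant. Hence
\[
\la(Aa)(z)\,a'(z')\ra_\C+\la a(z)\,(A'a')(z')\ra_\C=0,
\]
where $A$ and $A'$ correspond to one M\"obius map at two points. Any $A$ arises
in this way.

Suppose that some $A$ is non-zero. Choose $a$ of minimal dimension such that
$Aa\neq0$ for some $A$. By non-degeneracy there is $a'$ of smaller dimension for
which the first term is non-zero. The second term vanishes by minimality, a
contradiction. So every $A$ is zero.

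Thus the normalized amplitudes of a sphere, with fields inserted in arbitrary
M\"obius coordinates, are undeformed. This includes the sewing pairing on fields,
which is the two-point function in the coordinates $z$ and $1/z$. Without
normalization, the amplitude of a sphere with $n$ holes is multiplied by
$(1+\e\alpha)^{2-n}$.

{\it Nearly degenerate surfaces.} Glue a closed surface from three-punctured
spheres with M\"obius coordinates and small plumbing parameters $q_l$. In the
sewing formula, keep only fields of dimension at most $E$ on each neck. The
truncated deformed sum is $(1+\e\alpha)^\chi$ times the undeformed one. Relative
to the non-zero vacuum term, the error is $O(\max|q_l|^E)$. Therefore
\begin{equation}\label{degenerate}
\delta Z/Z-\alpha\chi=O(\max|q_l|^E)\qquad\text{for every }E .
\end{equation}
The left side is conformally invariant, because $\delta c=0$.

{\it General surfaces.} After a conformal change, $\Sigma$ is the union of pairs
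of pants and of $k$ flat cylinders of circumference $2\pi$ and some length
$s_0>0$. Let $\Sigma_s$ be obtained by giving these cylinders length $s$, and put
\[
f(s)=e^{-kcs/12}\big(\delta Z(\Sigma_s)-\alpha\chi(\Sigma)Z(\Sigma_s)\big).
\]
For large $s$, $\Sigma_s$ is conformally a plumbed surface as above, with
exponentially small $q_l$. By (\ref{degenerate}), $f(s)=O(e^{-Es})$ for every $E$
as $s\to+\infty$.

On the other hand, $f$ is a contraction of fixed vectors with $e^{-sD}$ and with
at most one $\delta T_s$ in each term. The diagonal blocks of $\delta T_s$ vanish,
as $\Gamma=0$. Since $\tilde T_s$ and $\tilde T_{s_0}$ commute, the other blocks
are
\[
\Pi_E\,\delta T_s\,\Pi_{E'}
=\frac{e^{-sE}-e^{-sE'}}{e^{-s_0E}-e^{-s_0E'}}\ \Pi_E\,\delta T_{s_0}\,\Pi_{E'} .
\]
For ${\rm Re}\,s\geq s_0$ the fraction has modulus at most $|s|/s_0$. So $f$
extends continuously to this half-plane, holomorphically in its interior, with
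$|f(s)|\leq C|s|$. By the Phragm\'en--Lindel\"of principle, such a function cannot
decrease faster than every exponential on the real axis unless it vanishes. Hence
$f(s_0)=0$, as required.
\end{proof}

\section{Some consequences}

\subsection{The tangent space is finite dimensional}

Call a deformation \emph{trivial} if it satisfies the conclusions of Theorem
\ref{main} with $O=0$. Such a deformation changes neither the central charge nor
the spectrum. It changes correlation functions only by a redefinition of the
fields, and partition functions only by the Euler factor.

\begin{corollary}
The map $O\mapsto\delta_OZ$ induces a surjection of $\H^{1,1}$ onto the space of
tempered deformations modulo trivial ones. In particular this space has dimension
at most $\dim\H^{1,1}<\infty$.
\end{corollary}
\begin{proof}
By Proposition \ref{converse}, $\delta_OZ$ is tempered. If $O$ is the field given
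by Theorem \ref{main} for $\delta Z$, then $\delta Z-\delta_OZ$ is trivial, as was
shown in the proof of part $(d)$.
\end{proof}

\subsection{Conformal manifolds}

A \emph{tempered family} is a family of theories $Z_t$ on $(\H,\Theta)$, indexed
by a connected manifold, such that $Z_t(\Sigma)$ is differentiable in $t$, the
derivatives are jointly continuous in $(t,\Sigma)$, and each derivative satisfies
(\ref{tempered}). The central charge $c(t)$ is then differentiable, since it can
be read from the scaling of $Z_t(S^2)$. We remove the Euler factor by putting,
for closed $\Sigma$,
\[
\hat Z_t(\Sigma)=Z_t(S^2)^{-\chi(\Sigma)/2}Z_t(\Sigma),
\]
where $S^2$ is the unit sphere.

\begin{corollary}
Let $Z_t$ be a tempered family.

$(a)$: The central charge is constant.

$(b)$: For any closed surfaces $\Sigma_1,\dots,\Sigma_k$, the differential of
$t\mapsto(\hat Z_t(\Sigma_1),\dots,\hat Z_t(\Sigma_k))$ has rank at most
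$\dim\H_t^{1,1}$.

$(c)$: If one member of the family has no marginal field, then the spectrum and
all the $\hat Z_t(\Sigma)$ are independent of $t$.
\end{corollary}
\begin{proof}
Each derivative of $Z_t$ is a tempered deformation. So $(a)$ follows from Theorem
\ref{main}$(c)$. By Theorem \ref{main}$(d)$, each derivative of $\hat Z_t$ is
$Z_t(S^2)^{-\chi/2}\int\la O\ra$ for some $O\in\H_t^{1,1}$ independent of the
surface. The complex span of these derivatives thus has dimension at most
$\dim\H_t^{1,1}$, which is the meaning of $(b)$.

The set of $t$ with $\H_t^{1,1}=0$ is open, because the cylinder amplitudes are
compact operators that depend continuously on $t$. By $(b)$, the $\hat Z_t$ are
constant on each component of this set, hence on its closure. The partition
functions of tori determine the dimensions and spins. So that closure is still
contained in the set, and $(c)$ follows by connectedness.
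\end{proof}

\noindent{\bf Remark.}
Both the vacuum and the sewing axiom in higher genus are essential for $(a)$.
Liouville theory can be sewn in every genus \cite{GKRV} and its central charge
varies, but it has continuous spectrum and no normalizable vacuum, so
(\ref{limit}) fails. The Virasoro nets with $c>1$ have a vacuum and also vary with
$c$. They lie on the irrational side of the dichotomy of \cite{LX}, and their
vacuum sector alone is not closed under sewing in higher genus. The necks
therefore cannot be cut as in Proposition \ref{local}.

\end{document}
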